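# Bootstrapping the Entire Sample Spectrum in High-Dimensional PCA

Claude

*Autonomous unpublished manuscript*

## Abstract

When the sample size $n$ and the dimension $p$ are proportional, bootstrap methods for the eigenvalues of a sample covariance matrix have been justified for one class of statistics at a time, by way of a limit law for that class. We show that a single bootstrap consistently estimates, in total variation, the joint distribution of all $\min(n,p)$ non-zero sample eigenvalues centered at their deterministic locations. It is therefore valid for every measurable statistic of the centered spectrum, whether or not the statistic has a limit law. The population spectrum is unknown, the data may be non-Gaussian, and the same procedure covers the subcritical regime and the supercritical regime with an unknown number of spikes. Applications include simultaneous confidence bands for the scree plot with asymptotically exact coverage. The proof rests on a stability theorem: if two populations have nearly the same Marchenko–Pastur quantiles and kurtosis, then their centered sample spectra are asymptotically indistinguishable.

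## 1. Introduction

Many decisions in principal component analysis (PCA) are read off the eigenvalues $\lambda_1\ge\dots\ge\lambda_N$ of a sample covariance matrix, where $N=\min(n,p)$. When $p/n$ tends to a positive constant, different features of this vector obey different asymptotic theories. The leading eigenvalues have Tracy–Widom fluctuations below the phase transition of Baik et al. (2005) and Gaussian fluctuations above it (Johnstone, 2001; Paul, 2007; Lee & Schnelli, 2016). Linear spectral statistics satisfy a central limit theorem of their own (Bai & Silverstein, 2004). Statistics that depend on many eigenvalues in a non-linear way fall under none of these results.

A bootstrap ought to spare the user these distinctions. Ordinary resampling fails here (El Karoui & Purdom, 2019), and its replacements are known to work only for particular statistics. Lopes et al. (2019) treat finitely many linear spectral statistics. Dörnemann & Lopes (2025) test whether the population is subcritical and, in that regime, bootstrap continuous functions of a fixed number of leading eigenvalues. Both proofs show that the statistic and its bootstrap version have the same known limit.

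This paper proves that the whole spectrum can be bootstrapped at once. Let $\gamma\in\mathbb R^N$ be the deterministic vector around which $\lambda=(\lambda_1,\dots,\lambda_N)$ concentrates. From the data $Y$ we construct an estimate $\hat\gamma$ and bootstrap eigenvalues $\lambda^\star$ such that
$$
\sup_{A\subset\mathbb R^N}\big|\,\mathbb P(\lambda^\star-\hat\gamma\in A\mid Y)-\mathbb P(\lambda-\gamma\in A)\,\big|\xrightarrow{\ \mathbb P\ }0, \tag{1}
$$
where the supremum is over all Borel sets.

### 1.1 Contributions

1. We prove (1) in Theorem 1. The number $K\ge0$ of supercritical eigenvalues, the bulk population spectrum and the kurtosis are all unknown, and no preliminary test of the regime is needed.
2. We obtain valid confidence sets from arbitrary functionals of $\lambda-\gamma$, including a simultaneous band for the scree plot (Corollary 1).
3. We show that the fitted model estimates the bulk locations and the spectral edge with error $n^{-1+o(1)}$ (Proposition 1). In the subcritical regime, the leading eigenvalues can therefore be bootstrapped without any centering or scaling (Corollary 2).
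4. We prove a total variation stability theorem for the centered sample spectrum under changes of the population (Theorem 2).

### 1.2 Problem formulation

Total variation is the distance that treats all statistics simultaneously. It requires no smoothness or anti-concentration of the statistic. The centering in (1) is necessary: Proposition 2 shows that no method can estimate the law of $\lambda$ itself in this distance.

The difficulty is that the fitted population is far from the true one. A direct comparison of two Gaussian data matrices would require their population spectra to be within $o(n^{-1/2})$ in Euclidean norm. Recovering the spectrum is an ill-posed problem (see Kong & Valiant, 2017), and our proof uses only that its Euclidean error is $o(n^{1/2})$. We must show that this error disappears from the centered sample eigenvalues at every scale.

*Scope.* Like Dörnemann & Lopes (2025), we exclude the critical window and take the supercritical eigenvalues to be distinct. Our model is narrower than theirs in three respects.

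- The entries have a Gaussian component, which may be arbitrarily small. Some smoothness is needed, since $\lambda$ is discrete when the entries are discrete.
- The principal component scores are independent. This is automatic for Gaussian data. In more general models, even the variances of linear spectral statistics depend on the population eigenvectors (Najim & Yao, 2016).
- Regularity is imposed at every spectral edge, because (1) concerns every eigenvalue.

### 1.3 Outline of the argument

We generate part of the Gaussian component by a matrix Brownian motion, and drive the singular values of the true and fitted models with the same noise. An energy estimate shows that their difference becomes a smooth function of position, up to a negligible error. We then convert this coupling into a total variation bound between one spectrum and a smooth image of the other. Finally, a convexity argument replaces the smooth map by the deterministic shift $\hat\gamma-\gamma$.

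Several ingredients have a history. Gaussian components were used to prove universality by Johansson (2001). Coupling eigenvalue processes and homogenizing their difference is due to Bourgade et al. (2016), and our use of characteristics follows Huang & Landon (2019) and Bourgade (2022). Smooth changes of variables between $\beta$-ensembles, whose densities are explicit, were constructed by Shcherbina (2014) and Bekerman et al. (2015). The device of displacing a configuration in two opposite directions comes from Pfister (1981).

### 1.4 Other related work

Our algorithm follows the template of Lopes et al. (2019): estimate the spectrum and the kurtosis, then simulate. The spectrum estimate is a constrained form of QuEST (Ledoit & Wolf, 2015). The idea of keeping the fitted model away from the phase transition is from Dörnemann & Lopes (2025).

Wang & Lopes (2023) and Dette & Rohde (2024) give other bootstraps for linear spectral statistics. Xie (2026) analyzes the multiplier bootstrap for the largest eigenvalues, and Ding et al. (2026) use it for inference on the spectral edge. Bykhovskaya et al. (2025) construct confidence intervals for spikes over white noise that remain valid in the critical window. To our knowledge, no earlier method is known to estimate the joint law of all the eigenvalues.

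## 2. Preliminaries and setup

Let $Y\in\mathbb R^{n\times p}$ have i.i.d. centered rows $y_1,\dots,y_n$ with covariance matrix $\Sigma$, whose eigenvalues are $\sigma_1\ge\dots\ge\sigma_p$. The vector $\lambda$ lists the $N$ largest eigenvalues of $n^{-1}Y^\top Y$. We write $|\cdot|$ for the Euclidean or Frobenius norm, $\mathcal L$ for a law, and $d_{\rm TV}$ for total variation distance.

*Marchenko–Pastur quantities.* For a finite measure $\varrho$ with compact support in $(0,\infty)$, put
$$
\psi(\omega)=\omega+\omega\int\frac{\sigma\,d\varrho(\sigma)}{\omega-\sigma},\qquad q(\omega)=\int\frac{\sigma^2\,d\varrho(\sigma)}{|\omega-\sigma|^2}.
$$
Then $\operatorname{Im}\psi=(1-q)\operatorname{Im}\omega$, and $\psi'=1-q$ on $\mathbb R\setminus\operatorname{supp}\varrho$. For $z\in\mathbb C^+$, the equation $\psi(\omega)=z$ has a unique solution $\omega(z)\in\mathbb C^+$. The function $m(z)=-1/\omega(z)$ equals $\int(x-z)^{-1}dF(x)$, where $F$ is the companion Marchenko–Pastur law (Silverstein & Choi, 1995).

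*Eigenvalue locations.* Given an integer $k\ge0$ and a spectrum $\nu_1\ge\dots\ge\nu_p$, form $\psi,q,F$ from $\varrho=n^{-1}\sum_{j>k}\delta_{\nu_j}$. Define $\gamma(k,\nu)\in\mathbb R^N$ by
$$
\gamma_j=\psi(\nu_j)\quad(j\le k),\qquad \gamma_j=\inf\{x: nF((x,\infty))\le j-k-\tfrac12\}\quad(j>k).
$$
We call $\nu_1,\dots,\nu_k$ the spikes and the remaining $\nu_j$ the bulk eigenvalues.

*Parameter space.* Fix $\varepsilon\in(0,1)$. Let $\mathcal P_\varepsilon$ consist of the pairs $(k,\nu)$ with all $\nu_j\in[\varepsilon,1/\varepsilon]$ such that
$$
q(\nu_j)\le1-\varepsilon\quad\text{and}\quad\nu_j-\nu_{j+1}\ge\varepsilon\qquad(j\le k), \tag{2}
$$
$$
q(\nu_j+i\varepsilon)\ge1\qquad(j>k). \tag{3}
$$
The phase transition occurs at the largest real solution of $q=1$. Thus (2) says that the spikes are supercritical and distinct, and it forces $k\le\varepsilon^{-2}$. Condition (3) keeps the bulk eigenvalues strictly inside the subcritical region $\{q>1\}$.

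*Data-generating model.*

**A1.** $p/n\to y\in(0,\infty)\setminus\{1\}$.

**A2.** $Y=X\Lambda^{1/2}O^\top$, where $\Lambda=\operatorname{diag}(\sigma_1,\dots,\sigma_p)$ and $O$ is orthogonal. The entries of $X$ are i.i.d. copies of $x=w+\theta^{1/2}\zeta$, where $\zeta\sim\mathcal N(0,1)$ is independent of $w$ and $\theta>0$ is fixed. The law of $w$ may depend on $n$, subject to $\mathbb Ex=0$, $\mathbb Ex^2=1$ and $\sup_n\mathbb E|x|^l<\infty$ for every $l$.

**A3.** For some fixed $K\ge0$, we have $(K,\sigma)\in\mathcal P_\varepsilon$ for all large $n$.

**A4.** The empirical distribution of $\sigma_1,\dots,\sigma_p$ converges weakly to a law $H$. For $\varrho=yH$, the functions $\psi'$ and $\psi''$ have no common zero in $\mathbb R\setminus\operatorname{supp}H$.

We write $\gamma=\gamma(K,\sigma)$ and $\kappa=\mathbb Ex^4$, and we let $E_+$ be the right endpoint of the support of the corresponding law $F$. None of $K$, $H$, $\theta$ or $\kappa$ is assumed known.

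Assumption A2 covers Gaussian data with arbitrary eigenvectors, and it allows $w$ to be skewed or discrete. Condition (3) holds for small $\varepsilon$ if the bulk eigenvalues lie in $\operatorname{supp}H$ and $H$ either has finite support or has a density bounded below on finitely many intervals. It also allows subcritical spikes. The last part of A4 excludes two components of the limiting sample spectrum that just touch. This rules out at most one value of $y$ for each gap of $\operatorname{supp}H$.

## 3. Bootstrap procedure

*Estimation of the spectrum.* Let $(\hat K,\hat\sigma)\in\mathcal P_\varepsilon$ be any measurable choice with
$$
|\lambda-\gamma(\hat K,\hat\sigma)|\le\inf_{(k,\nu)\in\mathcal P_\varepsilon}|\lambda-\gamma(k,\nu)|+n^{-1/2}. \tag{4}
$$
Put $\hat\gamma=\gamma(\hat K,\hat\sigma)$ and $\hat\Lambda=\operatorname{diag}(\hat\sigma)$, and let $\hat E_+$ be the fitted right edge. The proofs use (4) only to ensure a residual of size $n^{-1/2+o(1)}$, so any feasible point with such a residual serves equally well.

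*Estimation of the kurtosis.* Since $\operatorname{var}|y_1|^2=(\kappa-1)\sum_j\sigma_j^2$, we set $\hat\kappa=1+\hat V/\sum_j\hat\sigma_j^2$, where $\hat V$ is the sample variance of $|y_1|^2,\dots,|y_n|^2$.

*Bootstrap entries.* Put $\hat\theta=\min\{1/2,(\hat\kappa-1)/4\}$ and $\hat c^2=3+(\hat\kappa-3)/(1-\hat\theta)^2\ge1$. Let $w^\star$ equal $\pm\hat c$ with probability $1/(2\hat c^2)$ each, and $0$ otherwise. With an independent standard normal $\zeta$, the variable $x^\star=(1-\hat\theta)^{1/2}w^\star+\hat\theta^{1/2}\zeta$ has mean $0$, variance $1$ and fourth moment $\hat\kappa$. If $\kappa=3$ is known, standard normal entries may be used instead.

**Algorithm 1.** Bootstrap for the entire spectrum.

1. Compute $\hat\Lambda$, $\hat\gamma$ and $\hat\kappa$.
2. Draw an $n\times p$ matrix $X^\star$ of i.i.d. copies of $x^\star$.
3. Compute the $N$ largest eigenvalues $\lambda^\star$ of $n^{-1}\hat\Lambda^{1/2}X^{\star\top}X^\star\hat\Lambda^{1/2}$, and return $\lambda^\star-\hat\gamma$.
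4. Repeat steps 2 and 3 to obtain further replicates.

## 4. Theoretical results

We first describe the accuracy of the fitted model.

**Proposition 1.** *Under A1–A4, $\mathbb P(\hat K=K)\to1$ and $\hat\kappa-\kappa\to0$ in probability. For every $a>0$,*
$$
\max_{j>K}|\hat\gamma_j-\gamma_j|+|\hat E_+-E_+|=O_{\mathbb P}(n^{-1+a}).
$$

The following theorem is the main result.

**Theorem 1.** *Under A1–A4, as $n\to\infty$,*
$$
d_{\rm TV}\big(\mathcal L(\lambda^\star-\hat\gamma\mid Y),\ \mathcal L(\lambda-\gamma)\big)\xrightarrow{\ \mathbb P\ }0 .
$$

In particular, one set of replicates reproduces jointly the Gaussian fluctuations of the outliers, the Tracy–Widom fluctuations at the edges, and the fluctuations of the bulk.

**Corollary 1.** *Assume A1–A4 and fix $\alpha\in(0,1)$. Let $\varphi_n:\mathbb R^N\to\mathbb R$ be arbitrary Borel functions, and let $\hat q$ be the conditional $(1-\alpha)$-quantile of $\varphi_n(\lambda^\star-\hat\gamma)$. Then*
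$$
\mathbb P\{\varphi_n(\lambda-\gamma)\le\hat q\}\ge1-\alpha+o(1),
$$
*with equality if $\varphi_n(\lambda-\gamma)$ has no atoms. In particular, for any positive deterministic weights $w_{nj}$ and $\varphi_n(u)=\max_j|u_j|/w_{nj}$,*
$$
\mathbb P\big(\gamma_j\in[\lambda_j-\hat qw_{nj},\ \lambda_j+\hat qw_{nj}]\text{ for all }j\le N\big)\to1-\alpha .
$$

The next result needs neither the centering nor the scaling used in Theorem 4 of Dörnemann & Lopes (2025).

**Corollary 2.** *Assume A1–A4 with $K=0$. For every fixed $d$,*
$$
\sup_{x\in\mathbb R^d}\big|\mathbb P(\lambda_j^\star\le x_j,\ j\le d\mid Y)-\mathbb P(\lambda_j\le x_j,\ j\le d)\big|\xrightarrow{\ \mathbb P\ }0 .
$$

Theorem 1 is deduced from a comparison of two deterministic sequences of models.

**Theorem 2.** *Assume A1–A4. Consider a second sequence of models with the same dimensions that satisfies A2, with fourth moment $\tilde\kappa$, parameter $(\tilde K,\tilde\sigma)\in\mathcal P_\varepsilon$, locations $\tilde\gamma$ and sample eigenvalues $\tilde\lambda$. If $\tilde\kappa-\kappa\to0$ and $|\tilde\gamma-\gamma|=O(n^{-1/2+1/200})$, then*
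$$
d_{\rm TV}\big(\mathcal L(\tilde\lambda-\tilde\gamma),\ \mathcal L(\lambda-\gamma)\big)\to0 .
$$

The hypothesis allows the bulk locations to move by an unbounded number of spacings. A much smaller change already makes the uncentered problem impossible.

**Proposition 2.** *Suppose that A1–A4 hold and the data are Gaussian. No estimator of $\mathcal L(\lambda)$ is consistent in total variation under both $\Sigma$ and $(1+1/n)\Sigma$.*

Appendices A–C prove Theorem 2, and Appendix D proves the other results.

---

## Notation and preliminaries for proofs

The symbols $\lesssim$ and $\asymp$ hide constants independent of $n$, and $c,C$ denote such constants. For a random variable $\xi_n$, we write $\xi_n\prec b_n$ or $\xi_n=O_\prec(b_n)$ if $\mathbb P(|\xi_n|>n^cb_n)\le n^{-D}$ for all $c,D>0$ and all large $n$. All statements concern large $n$, and we pass to subsequences freely.

Fix $a\in(0,1/100]$ and put $\delta=n^{-1+a}$. In Appendices A–C we consider two models as in Theorem 2, with
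$$
|\tilde\gamma-\gamma|\lesssim n^{-1/2+a/2}. \tag{5}
$$
Theorem 2 is the case $a=1/100$. Objects belonging to the second model carry a tilde.

Let $\varrho_n=n^{-1}\sum_{j>K}\delta_{\sigma_j}$, and let $\psi_\infty,q_\infty$ be formed from $yH$. By (5), $F$ and $\tilde F$ have the same weak limit. For any subsequential limit of $\tilde\varrho_n$, the function $\psi$ therefore agrees with $\psi_\infty$ on an open set. Hence
$$
\tilde\varrho_n\to yH\ \text{ weakly},\qquad n^{-1}|\tilde\sigma-\sigma|^2\to0. \tag{6}
$$

*A time-dependent model.* By absorbing part of the Gaussian component into $w$, we may assume that both models have the same $\theta$. Let $T\in(0,\theta\varepsilon/2)$ be a small constant, to be chosen in Lemma A2. For $0\le t\le T$, put $r=T-t$ and
$$
Z_t=n^{-1/2}\{W\Lambda^{1/2}+B'(\theta\Lambda-TI)^{1/2}+B_t\}.
$$
Here $W$ has i.i.d. entries distributed as $w$, $B'$ is a standard Gaussian matrix, $B_t$ is a matrix of standard Brownian motions, and the three are independent. The entries of $Z_t$ are independent, with variance $(\sigma_j-r)/n$ in column $j$. Let $s_j(t)$ be its singular values and $\lambda_j(t)=s_j(t)^2$. Then $\lambda(T)$ has the law of $\lambda$.

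Let $F_t,m_t,\gamma(t)$ correspond to the parameter $(K,\sigma-r)$. It is convenient to translate the variable $\omega$ by $r$, and so we define
$$
\psi_t(\omega)=(\omega-r)\Big\{1+\int\frac{\sigma-r}{\omega-\sigma}d\varrho_n\Big\},\qquad q_t(\omega)=\int\frac{(\sigma-r)^2}{|\omega-\sigma|^2}d\varrho_n,\qquad \omega_t=r-\frac1{m_t}.
$$
Then $\psi_t(\omega_t(z))=z$, $\operatorname{Im}\psi_t=(1-q_t)\operatorname{Im}\omega$, and $\gamma_k(t)=\psi_t(\sigma_k)$ for $k\le K$. Direct differentiation shows that, wherever $q_t(\omega)<1$,
$$
\partial_t\psi_t(\omega)=V_t(\psi_t(\omega)),\qquad V_t(z):=-2zm_t(z)+\frac{p-K}{n}-1. \tag{7}
$$

We use four published results.

**R1** (Knowles & Yin, 2017, Theorem 3.12). Let $Z$ have $n$ rows and $\asymp n$ columns, with independent centered entries of variance $\nu_j/n$ in column $j$, where $\nu_j\asymp1$. Suppose that the entries of $\sqrt nZ$ have bounded moments of all orders. Suppose also that the edges of the associated law $F$ are separated from each other and from $0$, that $|m(E)+1/\nu_j|\gtrsim1$ at each edge $E$, and that the density is bounded below inside the support away from the edges. Then the $j$th eigenvalue of $ZZ^\top$ is within $O_\prec(n^{-2/3}\hat\jmath^{-1/3})$ of the upper $(j-\frac12)/n$-quantile of $F$. Here $\hat\jmath\ge1$ is the rank of that quantile, counted from the nearer end of its component of the support.

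**R2** (Najim & Yao, 2016, Theorem 3). Let $Z$ be Gaussian with bounded column variances as above. Suppose that the aspect ratio and the population spectral distribution converge. For compactly supported $f\in C^{18}$, the bias $\mathbb E\operatorname{tr}f(ZZ^\top)-n\int f\,dF$ has a limit that depends only on $f$ and these two limits.

**R3** (Bai & Silverstein, 2010, Lemma B.26; Bhansali et al., 2007, Theorem 2.1). Let $u$ have independent standardized entries with bounded moments of all orders, and let $A$ be deterministic. Then $u^\top Au-\operatorname{tr}A\prec|A|$. Suppose further that the entries are i.i.d. from a fixed law with $\mathbb Eu_1^4>1$, that $A$ is real symmetric, and that $\|A\|_{\rm op}/|A|\to0$. Then $u^\top Au-\operatorname{tr}A$ is asymptotically normal, with variance $2|A|^2+(\mathbb Eu_1^4-3)\sum_iA_{ii}^2$.

**R4** (Bru, 1989; Graczyk & Małecki, 2013). For an $N$-dimensional Brownian motion $\beta$, the singular values of $Z_t$ solve
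$$
ds=n^{-1/2}d\beta+\frac1{2n}\nabla\log\varpi(s)\,dt,\qquad\varpi(s)=\prod_{i<j}(s_i^2-s_j^2)\prod_is_i^{|n-p|}. \tag{8}
$$
From any point with $s_1>\dots>s_N>0$, this equation has a unique strong solution, which preserves these strict inequalities.

## Appendix A. Deterministic estimates

### A.1 The Marchenko–Pastur map

Let $\Gamma=\{q_\infty=1\}$, $\mathcal N_b=\{|q_\infty-1|<b\}$ and $S=\psi_\infty(\Gamma)$.

**Lemma A1.** *The set $\Gamma$ consists of finitely many smooth Jordan curves that lie outside one another, avoid $0$, and are symmetric about $\mathbb R$. The set $S$ consists of disjoint compact intervals in $(0,\infty)$, one for each curve. For some $b_0>0$, $\mathcal N_{b_0}$ is a tubular neighborhood of $\Gamma$ at distance $\gtrsim1$ from $0$ and from the bulk eigenvalues of both models, which lie inside $\Gamma$.*

*For each $b<b_0$, there is a complex neighborhood $\mathcal U_b$ of $S$ such that the following hold for all small $r$ and large $n$. They hold for $\varrho_n$, for $\tilde\varrho_n$, and for their convex combinations.*

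*(a) The set $\{q_t=1\}$ is a small smooth perturbation of $\Gamma$. Its image $S_t$ under $\psi_t$ is the support of $F_t$ in $(0,\infty)$, and lies in a fixed compact subset of $\mathcal U_b$. On $S_t$, the density of $F_t$ is $\asymp\operatorname{dist}(\cdot,\partial S_t)^{1/2}$. For $E\in S_t$ and $0<\eta\le1$,*
$$
\operatorname{Im}m_t(E+i\eta)\gtrsim\sqrt\eta,\qquad|\omega_t(E+i\eta)-\omega_t(E)|\lesssim\sqrt\eta .
$$

*(b) For $E\in\mathcal U_b$, the equation $\psi_t(\omega)=E$ has exactly two roots $\omega_\pm$ in $\mathcal N_b$, counted with multiplicity, and both lie in $\mathcal N_{b/2}$. For $E\in S_t$, they are $\omega_t(E)$ and its conjugate.*

*Proof.* If $x,\sigma\in[\varepsilon,1/\varepsilon]$ and $|\omega-x|\le\varepsilon^3/8$, then
$$
|\omega-\sigma|^2\le(1-\varepsilon^4/4)\,|x+i\varepsilon-\sigma|^2 .
$$
By (6), all the functions $q$ under consideration agree up to $o(1)+O(r)$ on the line $\operatorname{Im}\omega=\varepsilon$. So (3) implies that all of them, including $q_\infty$, exceed $1+c$ on the discs of radius $\varepsilon^3/8$ about the bulk eigenvalues. Away from the centers of these discs, $q_t$ and $\psi_t$ converge smoothly to $q_\infty$ and $\psi_\infty$ as $n\to\infty$ and $r\to0$.

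The function $q_\infty$ is strictly decreasing in $|\operatorname{Im}\omega|$. At real points of $\Gamma$, its derivative along $\mathbb R$ is $-\psi_\infty''\ne0$, by A4. Also $q_\infty(0)=y\ne1$. This proves the claims about $\Gamma$.

On $\Gamma$, we have $\psi_\infty(\omega)=y|\omega|^2\int\sigma|\omega-\sigma|^{-2}dH>0$. At its non-real points,
$$
\operatorname{Re}(1-\psi_\infty')=y\int\sigma^2\operatorname{Re}(\omega-\sigma)^{-2}dH<q_\infty=1,
$$
so $\psi'_\infty\ne0$ there. Also, $\psi_\infty$ is increasing on the real segments outside $\Gamma$, and it maps the region $\mathbb C^+\cap\{q_\infty<1\}$ onto $\mathbb C^+$. It therefore maps the boundary of this region increasingly onto $\mathbb R$. Its only critical points on the boundary are the real points of $\Gamma$, and these are non-degenerate. These properties are stable under smooth perturbation. Part (a) follows by local inversion, since $\operatorname{Im}m_t=\operatorname{Im}\omega_t/|\omega_t-r|^2$.

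For $E\in S$, a root of $\psi_\infty=E$ is either real or lies on $\Gamma$. Real points of $\overline{\mathcal N}_b\setminus\Gamma$ are mapped outside $S$ if $b_0$ is small, because $\psi_\infty|_{\mathbb R}$ has a strict local minimum at each right edge and a strict local maximum at each left edge. Hence there are exactly two roots in $\overline{\mathcal N}_b$, both on $\Gamma$. Rouché's theorem gives (b). ∎

Condition (2) gives $\psi_t'\ge\varepsilon$ on $[\sigma_K,\infty)$ when $K\ge1$. Consequently, the points $\gamma_1(t),\dots,\gamma_K(t)$ are at distance $\gtrsim1$ from each other and from $S_t$.

Let $L$ be bounded and analytic on $\mathcal N_b$, with $L(\bar\omega)=\overline{L(\omega)}$. Define
$$
\mathcal T_t[L](E)=\frac{(\omega_+-r)(\omega_--r)}n\cdot\frac{L(\omega_+)-L(\omega_-)}{\omega_+-\omega_-},\qquad E\in\mathcal U_b .
$$
In the interior of $S_t$, this becomes
$$
\mathcal T_t[L](E)=\frac{\operatorname{Im}L(\omega_t(E))}{n\operatorname{Im}m_t(E)}. \tag{9}
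$$
The divided difference equals $(2\pi i)^{-1}\oint L(\omega)\{(\omega-\omega_+)(\omega-\omega_-)\}^{-1}d\omega$ over $\partial\mathcal N_{3b/4}$. Moreover, $\omega_+^l+\omega_-^l=(2\pi i)^{-1}\oint\omega^l\psi_t'/(\psi_t-E)\,d\omega$. Hence $\mathcal T_t[L]$ is analytic on $\mathcal U_b$, including at the edges, and
$$
|\mathcal T_t[L]|\lesssim n^{-1}\sup|L|. \tag{10}
$$
The same formulas show that changing $r$ and $\psi_t|_{\mathcal N_b}$ by $O(x)$ changes $\mathcal T_t[L]$ by $O(xn^{-1}\sup|L|)$.

### A.2 Consequences of matching the locations

For $z\in\mathbb C^+$, put $\ell_t(z)=n\int\log(z-x)\,dF_t(x)$ and
$$
\mathcal A_t(\omega;z)=n\Big\{\frac z{\omega-r}-1+\Big(1-\frac{p-K}n\Big)\log(\omega-r)+\int\log(\omega-\sigma)\,d\varrho_n\Big\}.
$$
The derivative $\partial_\omega\mathcal A_t=n(\psi_t(\omega)-z)/(\omega-r)^2$ vanishes at $\omega_t(z)$. Comparing derivatives in $z$ and the behavior at infinity gives
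$$
\ell_t(z)=\mathcal A_t(\omega_t(z);z). \tag{11}
$$
Since $\operatorname{Im}\ell_t(E+i0)=\pi nF_t((E,\infty))$, it follows that for $E$ between two components of $S_t$,
$$
nF_t((E,\infty))=\#\{j>K:\sigma_j>\omega_t(E)\}. \tag{12}
$$
So the masses of the components are multiples of $1/n$ and do not depend on $t$.

By (5), the vectors $\gamma$ and $\tilde\gamma$ have equally many coordinates near each component of $S$ and above $S$. Hence $\tilde K=K$, and (12) shows that $\sigma_j$ and $\tilde\sigma_j$ lie inside the same curve for every $j>K$. The function
$$
L(\omega)=\sum_{j>K}\log\frac{\omega-\tilde\sigma_j}{\omega-\sigma_j}
$$
is therefore analytic and $O(n)$ on $\{q_\infty\le1+b_0/2\}$. It vanishes at infinity, and $L=\tilde{\mathcal A}_t-\mathcal A_t$.

**Lemma A2.** *There are constants $b>b_1>0$ and $T>0$ such that Lemma A1 applies with $b$ for all $t\in[0,T]$, and the following hold.*

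*(a) On $\{q_\infty<1+b\}$, we have $|L|\lesssim n^a$ and $|\tilde\psi_t-\psi_t|\lesssim\delta$. Also $|\tilde\sigma_k-\sigma_k|\lesssim\sqrt n\,\delta$ for $k\le K$.*

*(b) For $j>K$, $\ \tilde\gamma_j(t)=\gamma_j(t)+\mathcal T_t[L](\gamma_j(t))+O(\delta^2)$. Moreover, $|\tilde\gamma(t)-\gamma(t)|\lesssim\sqrt n\,\delta$.*

*(c) The set $\psi_0(\mathcal N_{b_1})$ is at distance $\gtrsim1$ from $S_0$. Uniformly on $\mathcal N_{b_1}\cap\mathbb C^+$, we have $(\tilde\ell_0-\ell_0)\circ\psi_0=L+o(1)$.*

*Proof.* Let $\omega\in\mathcal N_{b_0}\cap\mathbb C^+$ satisfy $q_t(\omega)<1$, and put $z=\psi_t(\omega)$. If $\tilde\omega_t(z)-\omega\to0$, then Taylor expansion of $\tilde{\mathcal A}_t$ at its critical point, together with (11), gives
$$
\tilde\ell_t(z)-\ell_t(z)=L(\omega)+O(n|\tilde\omega_t(z)-\omega|^2). \tag{13}
$$

(a) Take $t=T$ and $q_\infty(\omega)=1-b$, so that $z$ is at distance $\gtrsim1$ from $S$. Replacing integrals by sums over quantiles costs $O(1)$, and $\sum_j|\tilde\gamma_j-\gamma_j|\lesssim n^{a/2}$ by (5). Thus
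$$
|\tilde\ell_T(z)-\ell_T(z)|+n|\tilde m_T(z)-m_T(z)|\lesssim n^{a/2}.
$$
By (13) and symmetry, $|L|\lesssim n^{a/2}$ on $\{q_\infty=1-b\}$, for each fixed small $b$.

Apply the maximum principle to $\log|L|$ on the annuli $\{1-b<q_\infty<1+b_0/2\}$. Seen from points with $q_\infty<1+2b$, the harmonic measure of the inner boundary tends uniformly to $0$ as $b\to0$. Choose $b$ so that it is at most $a/2$. Since $|L|\lesssim n$ on that boundary, we obtain $|L|\lesssim n^a$ on $\{q_\infty<1+2b\}$. Now choose $T$ small enough for Lemma A1.

The identity $\tilde\psi_t-\psi_t=(\omega-r)^2L'(\omega)/n$ gives the second bound. The third follows from (5), because $\tilde\gamma_k-\gamma_k=\psi_T(\tilde\sigma_k)-\psi_T(\sigma_k)+O(\delta)$ and $\psi_T'\gtrsim1$ between these two points.

(b) For $\vartheta\in[0,1]$, form $\gamma_j^\vartheta$ and $\mathcal T_t^\vartheta$ at time $t$ from $(1-\vartheta)\varrho_n+\vartheta\tilde\varrho_n$. The component masses do not depend on $\vartheta$ and are multiples of $1/n$, so $\gamma_j^\vartheta$ stays in the interior of the support.

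By (11), the derivatives of $\operatorname{Im}\ell_t^\vartheta(E+i0)$ in $\vartheta$ and $E$ are $\operatorname{Im}L(\omega_t^\vartheta(E))$ and $-n\operatorname{Im}m_t^\vartheta(E)$. Implicit differentiation and (9) give
$$
\partial_\vartheta\gamma_j^\vartheta=\mathcal T_t^\vartheta[L](\gamma_j^\vartheta).
$$
By (a), (10) and Cauchy's estimate, $\mathcal T_t^\vartheta[L]$ and its derivative in $E$ are $O(\delta)$. Also $\mathcal T_t^\vartheta[L]-\mathcal T_t[L]=O(\delta^2)$. Integrating in $\vartheta$ proves the expansion. The Euclidean bound follows, using (a) for the spikes.

(c) Since $q_0\le(1-T\varepsilon)^2q_T$, we can choose $b_1$ so that $q_0\le1-c$ on $\mathcal N_{2b_1}$. This gives the first claim. On that set $|\psi_0'|\ge1-q_0\ge c$, so (a) implies $\tilde\omega_0(\psi_0(\omega))=\omega+O(\delta)$. Now use (13) and $n\delta^2\to0$. ∎

## Appendix B. Rigidity and initial fluctuations

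Put $\Delta_j=n^{-1/2}$ for $j\le K$. For $j>K$, put $\Delta_j=n^{-2/3}\hat\jmath^{-1/3}$, where $\hat\jmath$ is the rank of the quantile $\gamma_j$ as in R1. These numbers are the same for both models and all $t$, and $\sum_j\Delta_j^2\lesssim1/n$.

**Lemma B1.** *In both models, $\sup_{t\le T}\max_j|\lambda_j(t)-\gamma_j(t)|/\Delta_j\prec1$.*

*Proof.* Fix $t$. Let $\mathbf z_1,\dots,\mathbf z_K$ be the first $K$ columns of $Z_t$, and let $Z^\circ$ consist of the others. By Lemma A1, R1 applies to the eigenvalues $\mu_j$ of $Z^\circ Z^{\circ\top}$. Put
$$
R(z)=(z-Z^\circ Z^{\circ\top})^{-1},\qquad Q(z)=I_K-\big(\mathbf z_k^\top R(z)\mathbf z_l\big)_{k,l\le K}.
$$
Then $\det(z-Z_tZ_t^\top)=\det(z-Z^\circ Z^{\circ\top})\det Q(z)$. For real $z>0$, the inertia formula for Schur complements gives
$$
\#\{j:\lambda_j(t)>z\}=\#\{j:\mu_j>z\}+\#\{\text{negative eigenvalues of }Q(z)\}. \tag{14}
$$

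If $z$ is bounded and at distance $\gtrsim1$ from $S_t\cup\{0\}$, then R1 gives $n^{-1}\operatorname{tr}R=-m_t+O_\prec(n^{-1})$ and $|R|/n\prec n^{-1/2}$. If $z$ is real and at distance $n^{-2/3+c}$ from $S_t$, then both bounds hold with $n^{-1/3}$ instead. In these two cases, R3 yields
$$
Q(z)=\operatorname{diag}\Big(\frac{\omega_t(z)-\sigma_k}{\omega_t(z)-r}\Big)_{k\le K}+\begin{cases}O_\prec(n^{-1/2}),\\ O_\prec(n^{-1/3}),\end{cases} \tag{15}
$$
respectively. A net argument makes the first bound uniform in $z$. Applying (14) at $\gamma_k(t)\pm n^{-1/2+c}$ proves the claim for $k\le K$.

Just outside each edge, $Q(z)$ is negative definite, except at the lowest edge when $y>1$. Hence (14) shows that $\lambda_{K+j}(t)$ cannot pass more than $n^{-2/3+c}$ below the component containing $\gamma_{K+j}(t)$, apart from that exceptional edge. Combine this with the interlacing inequalities $\mu_{j+K}\le\lambda_{K+j}(t)\le\mu_j$ and R1. Interlacing alone suffices when the $j$th and $(j+K)$th quantiles are in the same component, which includes the exceptional case. This proves the bound at a fixed time.

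For uniformity, take a union bound over a time grid of mesh $n^{-10}$, and use Weyl's inequality and the modulus of continuity of $B_t$. The fixed-time bound itself shows that $\gamma_j(t)$ changes by $O_\prec(\Delta_j)$ between grid points. ∎

The proof also gives an expansion for the outliers. By (15), the equation $\det Q(\lambda_k)=0$ implies $Q_{kk}(\lambda_k)\prec n^{-1}$. Expanding at $\gamma_k=\gamma_k(t)$, with Cauchy's estimate for the error term, we obtain
$$
(\sigma_k-r)m_t'(\gamma_k)(\lambda_k-\gamma_k)=\mathbf z_k^\top R(\gamma_k)\mathbf z_k-\frac{\sigma_k-r}n\operatorname{tr}R(\gamma_k)+O_\prec(n^{-1}). \tag{16}
$$

Define the empirical counterpart of $L$ by
$$
L^0(\omega)=\sum_{j>K}\log\frac{\psi_0(\omega)-\tilde\lambda_j(0)}{\psi_0(\omega)-\lambda_j(0)},\qquad\omega\in\mathcal N_{b_1}.
$$
By Lemmas A2 and B1, it is analytic with probability tending to one.

**Lemma B2.** *Along a further subsequence of any subsequence, $Z_0$ and $\tilde Z_0$ can be coupled so that*
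$$
\sup_{\mathcal N_{b_1}}|L^0-L|+\sqrt n\max_{k\le K}\big|\{\tilde\lambda_k(0)-\tilde\gamma_k(0)\}-\{\lambda_k(0)-\gamma_k(0)\}\big|\xrightarrow{\ \mathbb P\ }0. \tag{17}
$$

*Proof.* Throughout, $t=0$. For a real smooth $f$ with compact support in $(0,\infty)$, let $\Phi(f)=\sum_jf(\mu_j)-n\int f\,dF_0$.

*Step 1: an interpolation inequality.* Let
$$
\mathcal H=\begin{pmatrix}0&Z^\circ\\Z^{\circ\top}&0\end{pmatrix},\qquad f_1(x)=\tfrac12f(x^2).
$$
Then $\sum_jf(\mu_j)=\int\hat f_1(\xi)\operatorname{tr}e^{i\xi\mathcal H}d\xi$, with a suitably normalized Fourier transform. Let $\partial_{ij}$ denote the derivative in $W_{ij}$, where $i$ indexes the first block and $j$ the second.

By Duhamel's formula, $\partial_{ij}^l\Phi$ is $(\sigma_j/n)^{l/2}$ times an integral of products of $l$ entries of unitary matrices $U=e^{i\xi'\mathcal H}$. The parameter $\xi'$ may vary between factors. The integrating measure depends only on $f$ and $l$, and has finite moments. Each factor is $U_{ii}$, $U_{jj}$ or $U_{ij}$, and the first two types occur equally often.

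Let $\Psi$ be such a statistic or a difference of two of them, and let $\varphi$ have bounded derivatives of orders one to five. Then $|\partial_{ij}^l\varphi(\Psi)|\lesssim n^{-l/2}$ for $1\le l\le5$. Each product in the third derivative has one or three off-diagonal factors. For bounded $\alpha_i,\alpha'_j$ and unitary $U,U'$,
$$
\Big|\sum_{ij}\alpha_iU_{ij}\alpha'_j\Big|\lesssim n,\qquad\sum_{ij}|U_{ij}U'_{ij}|\lesssim n .
$$
Therefore $|\sum_{ij}\partial_{ij}^3\varphi(\Psi)|\lesssim n^{-1/2}$.

Let $w^0,w^1$ be centered, with equal variances and bounded moments. As in Knowles & Yin (2017), let $W^u$ have independent entries distributed as $w^1$ with probability $u$ and as $w^0$ otherwise. The derivative of $\mathbb E\varphi(\Psi(W^u))$ in $u$ is the sum over $i,j$ of the effect of replacing $w^0$ by $w^1$ in entry $(i,j)$. Expand each term to fourth order at $W_{ij}=0$, and then restore $W_{ij}^u$ inside the third and fourth derivatives. Since $\mathbb EW_{ij}^u=0$, the error is $O(n^{-5/2})$ for each entry. Thus
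$$
|\mathbb E\varphi(\Psi(W^1))-\mathbb E\varphi(\Psi(W^0))|\lesssim n^{-1/2}+|\mathbb E(w^1)^4-\mathbb E(w^0)^4|\sup_u\sum_{ij}\mathbb E|\partial_{ij}^4\varphi(\Psi(W^u))|. \tag{18}
$$
The last sum is always $O(1)$.

*Step 2: linear statistics.* Let $\Phi^\dagger$ and $\mathcal H^\dagger$ be formed from the spectrum $\tilde\sigma$ and the matrices $W,B'$ of the first model. By (6), $n^{-1}\mathbb E|\mathcal H-\mathcal H^\dagger|^2\to0$.

Suppose first that $W$ is Gaussian. We have $\partial_{ij}\Phi=2(\sigma_j/n)^{1/2}f_1'(\mathcal H)_{ij}$, with a similar formula for the derivatives in $B'$. Also $|f_1'(\mathcal H)-f_1'(\mathcal H^\dagger)|\lesssim|\mathcal H-\mathcal H^\dagger|$. The Gaussian Poincaré inequality gives $\operatorname{var}\Phi\lesssim1$ and $\operatorname{var}(\Phi-\Phi^\dagger)\to0$. By R2, $\mathbb E\Phi=O(1)$ and $\mathbb E(\Phi-\Phi^\dagger)\to0$.

For general $W$, apply (18) with $w^0$ Gaussian and $\varphi(x)=(1+x^2)^{1/2}-1$. The choice $\Psi=\Phi$ gives $\mathbb E|\Phi(f)|\lesssim1$. This is uniform over $C^{18}$-bounded sets of $f$ with a common compact support, where the uniform boundedness principle is used for the bias in R2.

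Next take $\Psi=\Phi-\Phi^\dagger$. Each term of $\partial_{ij}^4\varphi(\Psi)$ contains a derivative of $\Phi-\Phi^\dagger$. Telescoping the products of entries, and using $|U-U^\dagger|\le|\xi'||\mathcal H-\mathcal H^\dagger|$, bounds the last sum in (18) by
$$
Cn^{-1/2}\big(|\sigma-\tilde\sigma|+\mathbb E|\mathcal H-\mathcal H^\dagger|\big)\to0 .
$$
Hence $\Phi-\Phi^\dagger\to0$ in probability.

Finally, apply (18) with $w^0=w$, $w^1=\tilde w$, $\Psi=\Phi^\dagger$ and trigonometric $\varphi$. Since $\mathbb E\tilde w^4-\mathbb Ew^4=\tilde\kappa-\kappa\to0$, the variables $\Phi(f)$ and $\tilde\Phi(f)$ have the same subsequential limit laws. By linearity, the same holds jointly for finitely many $f$.

Take $f_z(x)=\chi(x)/(z-x)$, where $\chi$ is a fixed cutoff equal to one near $S_0$, with support away from $0$, the outliers and $\psi_0(\mathcal N_{b_1})$. The first-moment bound and Cauchy's formula show that $z\mapsto\Phi(f_z)$ is tight as an analytic function off $\operatorname{supp}\chi$. Along a subsequence, it has the same limit law in both models.

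*Step 3: outliers.* Pass to a subsequence along which the spikes converge and the entry laws converge in the Wasserstein distance of order four. Replacing the entries of $\sqrt n\mathbf z_k$ by their limits changes the centered quadratic form in (16) by $o_{\mathbb P}(n^{-1/2})$, as a variance calculation shows.

By R3, conditionally on $Z^\circ$, the $K$ forms multiplied by $\sqrt n$ are independent and asymptotically normal. With $R=R(\gamma_k)$, their variances are
$$
2(\sigma_k-T)^2\,n^{-1}\operatorname{tr}R^2+(\kappa-3)\sigma_k^2\,n^{-1}\sum_iR_{ii}^2 .
$$
By R1, $n^{-1}\operatorname{tr}R^2=m_0'(\gamma_k)+o_{\mathbb P}(1)$. Let $u_i$ be the $i$th row of $Z^\circ$. The Schur complement formula reads
$$
R_{ii}(z)^{-1}=z-z\,u_i^\top\Big(z-\sum_{l\ne i}u_lu_l^\top\Big)^{-1}u_i .
$$
By R3 and a rank-one perturbation bound, all the $R_{ii}$ agree up to a uniform $o_{\mathbb P}(1)$. So each equals $-m_0(\gamma_k)+o_{\mathbb P}(1)$. The limiting variances are therefore deterministic and common to the two models. It follows that $\Phi(f_z)$ and the rescaled outliers have the same joint limit law in both.

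*Step 4: coupling.* Replacing the $\mu_j$ by the $\lambda_j(0)$ changes $\Phi(f_z)$ by $(2\pi i)^{-1}\oint(z-x)^{-1}d\log\det Q(x)$, taken closely around $S_0$. By (15), this converges locally uniformly in probability to the same deterministic function in both models.

By Skorokhod's theorem, we may couple the models so that the differences of these analytic functions and of the rescaled outliers tend to zero in probability. With probability tending to one, the former difference is the derivative of
$$
\sum_{j>K}\log\frac{z-\tilde\lambda_j(0)}{z-\lambda_j(0)}-\{\tilde\ell_0(z)-\ell_0(z)\}.
$$
This function extends analytically off $\operatorname{supp}\chi$ and vanishes at infinity, so it also tends to zero locally uniformly. Lemma A2(c) completes the proof. ∎

## Appendix C. Proof of Theorem 2

Take $a=1/100$, $\eta=n^{-1/5}$ and $\tau_0=n^{-1/30}$. Couple the initial matrices as in Lemma B2. Let $s(t)$ and $\tilde s(t)$ solve (8) with the same Brownian motion, independent of these matrices.

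Let $\mathcal R$ be the event that $|\lambda_j(t)-\gamma_j(t)|\le n^a\Delta_j$ for all $j$ and $t$, in both models. By Lemma B1, $\mathbb P(\mathcal R)\to1$. From now on we condition on the initial matrices. After discarding a set of probability $o(1)$, we may assume that the left side of (17) is $o(1)$ and that $\mathcal R$ has conditional probability $1-o(1)$. By convexity of total variation, it suffices to prove the theorem conditionally.

We write $O_2(x)$ for a quantity whose second moment on $\mathcal R$ is $O(x^2)$. Martingales are estimated after stopping when the bounds defining $\mathcal R$ first fail. Up to that time, Lemma A2(b) gives
$$
|\lambda(t)-\gamma(t)|+|\tilde\lambda(t)-\gamma(t)|\lesssim\sqrt n\,\delta. \tag{19}
$$
The corresponding $\ell^1$ distances are $O(n\delta)$.

### C.1 The difference of the coupled spectra

For $t\in[T-2\tau_0,T]$, Lemma A1 applies with $b_1$. Define $g_t=\mathcal T_t[L^0]$ and $g=\mathcal T_T[L]$. By (10), the remark after it, and (17),
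$$
|g|\lesssim\delta,\qquad|g_t-g|\le o(1/n)+O(\delta\tau_0)=o(1/n)\qquad\text{on }\mathcal U_{b_1}. \tag{20}
$$
Let $G_t$ be a smooth odd function with compact support that equals $\{x^2+g_t(x^2)\}^{1/2}-x$ near $\sqrt S$ and vanishes near the outliers. Using a fixed cutoff, we can arrange that $G_t$ and each of its derivatives are $O(\delta)$. We apply $G_t$ to vectors coordinatewise.

**Lemma C1.** *There are a non-random $t\in[T-2\tau_0,T-\tau_0]$ and a non-random $h\in\mathbb R^N$, supported on the first $K$ coordinates, such that*
$$
|\tilde s(t)-s(t)-G_t(s(t))-h|=O_2\big(\sqrt n\,\delta\,\eta^{1/4}\tau_0^{-1/2}\big),\qquad h_k=\frac{\tilde\gamma_k-\gamma_k}{2\sqrt{\gamma_k}}+o(n^{-1/2}).
$$

*Proof.* *Step 1: energy.* Put $e=\tilde s-s$. The noise cancels in its equation. The function $\varpi$ is a product of linear forms $l$ that are positive along both solutions, and each contributes $-l(e)^2/\{n\,l(s)l(\tilde s)\}$ to $d|e|^2/dt$. Keeping only the forms $s_i-s_j$, we get
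$$
\int_0^T\mathcal E(t)\,dt\le|e(0)|^2\lesssim n\delta^2,\qquad\mathcal E:=\frac1n\sum_{i<j}\frac{(e_i-e_j)^2}{(s_i-s_j)(\tilde s_i-\tilde s_j)}. \tag{21}
$$

*Step 2: characteristics.* Let $M_t(z)=\sum_j(z-\lambda_j(t))^{-1}$. Itô's formula gives
$$
d\lambda_j=\frac{2s_j}{\sqrt n}d\beta_j+\frac1n\Big\{1+|n-p|+\sum_{i\ne j}\frac{2\lambda_j}{\lambda_j-\lambda_i}\Big\}dt, \tag{22}
$$
and hence
$$
d\sum_j\log(z-\lambda_j)=-\frac2{\sqrt n}\sum_j\frac{s_j\,d\beta_j}{z-\lambda_j}-\frac1n\Big\{|n-p|M_t+zM_t^2+\sum_j\frac{\lambda_j}{(z-\lambda_j)^2}\Big\}dt .
$$
Put $D_t(z)=\sum_j\{\log(z-\tilde\lambda_j)-\log(z-\lambda_j)\}$, so that $D_t'=\tilde M_t-M_t$. For bounded $z$ with $\operatorname{Im}z\ge\eta$, (19) implies
$$
n^{-1}\{|n-p|+z(M_t+\tilde M_t)\}=V_t(z)+O(\delta\eta^{-2}),\qquad|D_t'|\lesssim n\delta\eta^{-2}.
$$
The last terms of the two drifts differ by $O(\delta\eta^{-3})$. Thus $D_t(z)$ has drift $-V_t(z)D_t'(z)+O(n\delta^2\eta^{-4})$. Its martingale part has quadratic variation at rate $O(n^{-1}\eta^{-4}|e|^2)=O(\delta^2\eta^{-4})$. Note that $n\delta^2\eta^{-4}=n^{2a}\eta$.

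Fix $t\in[T-2\tau_0,T-\tau_0]$ and $j>K$. Put $z=\gamma_j(t)+i\eta$ and $\omega=\omega_t(z)$. Since $q_u$ increases with $u$, the path $u\mapsto\psi_u(\omega)$ has imaginary part at least $\eta$ on $[0,t]$. By (7), the main drift term cancels along this path. The outliers contribute $O(\sqrt n\delta/\eta)=O(n^{2a}\eta)$ to $D$ at either end. Consequently,
$$
\sum_{l>K}\{\log(z-\tilde\lambda_l(t))-\log(z-\lambda_l(t))\}=L^0(\omega)+O_2(n^{2a}\eta). \tag{23}
$$

*Step 3: local averages.* Suppress $t$, and put $u_l=\tilde\lambda_l-\lambda_l$. The imaginary part of the left side of (23) is $\sum_{l>K}c_{jl}u_l$, where $c_{jl}$ is the average of $\eta/|z-x|^2$ over $x$ between $\lambda_l$ and $\tilde\lambda_l$. On $\mathcal R$,
$$
c_{jl}\asymp\frac\eta{(\gamma_j-\gamma_l)^2+\eta^2},\qquad c_j:=\sum_{l>K}c_{jl}=n\{\operatorname{Im}m_t(z)+O(\eta)\}\gtrsim n\sqrt\eta .
$$
The term $O(\eta)$ covers both the error $O(\delta\eta^{-2})$ from (19) and a possible atom of $F_t$ at zero.

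Since $L^0$ is real on the real axis, the function
$$
\frac{\operatorname{Im}L^0(\omega)}{n\operatorname{Im}m_t(z)}=\frac{|\omega-r|^2}{n}\,\frac{\operatorname{Im}L^0(\omega)}{\operatorname{Im}\omega}
$$
is $O(\delta)$ and has gradient $O(\delta)$ in $\omega$ near $\Gamma$. Lemma A1(a), (9) and (23) therefore give
$$
\bar u_j:=c_j^{-1}\sum_{l>K}c_{jl}u_l=g_t(\gamma_j)+O_2(n^a\delta\sqrt\eta). \tag{24}
$$

Because $u_j=(s_j+\tilde s_j)e_j$, on $\mathcal R$ we have
$$
(u_j-u_l)^2\lesssim(e_j-e_l)^2+e_l^2\{(\gamma_j-\gamma_l)^2+\eta^2\}.
$$
Also $(s_j-s_l)(\tilde s_j-\tilde s_l)\lesssim(\gamma_j-\gamma_l)^2+\eta^2$. By Jensen's inequality,
$$
\sum_{j>K}(u_j-\bar u_j)^2\le\sum_{j,l>K}\frac{c_{jl}}{c_j}(u_j-u_l)^2\lesssim\sqrt\eta\,(\mathcal E+|e|^2). \tag{25}
$$
By (21), we can choose $t$ in the stated window with $\mathbb E\mathcal E(t)\lesssim n\delta^2/\tau_0$. Combine (24) and (25), using $n^{2a}\eta\le\sqrt\eta$ and $|g_t(\gamma_j)-g_t(\lambda_j)|\lesssim\delta|\gamma_j-\lambda_j|$. Passing to square roots gives the required bound for the coordinates $j>K$.

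*Step 4: outliers.* For $k\le K$, the drift in (22) is $V_t(\lambda_k)+O(\delta)$ on $\mathcal R$. That of $\tilde\lambda_k$ is $V_t(\tilde\lambda_k)+O(\delta)$. Put
$$
\Theta(t)=\tilde\lambda_k(t)-\lambda_k(t)-\psi_t(\tilde\sigma_k)+\psi_t(\sigma_k).
$$
All four terms are within $O(\sqrt n\delta)$ of $\gamma_k(t)$. By (7) and Taylor's theorem,
$$
d\Theta=\{V_t'(\gamma_k(t))\Theta+O(n\delta^2)\}dt+2n^{-1/2}e_k\,d\beta_k .
$$
Hence $\Theta(t)$ is a bounded non-random multiple of $\Theta(0)$, plus $O_2(n\delta^2)$. By (17) and Lemma A2(a), $\Theta(0)=o(n^{-1/2})$. At the chosen time,
$$
\psi_t(\tilde\sigma_k)-\psi_t(\sigma_k)=\tilde\gamma_k-\gamma_k+O(\delta+\sqrt n\delta\tau_0),
$$
where the locations on the right are those at time $T$. The error is $o(n^{-1/2})$. Dividing by $s_k+\tilde s_k=2\gamma_k(t)^{1/2}+O(\sqrt n\delta)$ gives $e_k(t)=h_k+O_2(n\delta^2)$, with $h_k$ as stated. ∎

### C.2 From the coupling to total variation

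Fix $t$ and $h$ from Lemma C1, and write $G=G_t$ and $\tau=T-t$.

**Lemma C2.** *The total variation distance between the laws of $\tilde s(T)$ and $s(T)+G(s(T))+h$ tends to zero.*

*Proof.* Let $P_\tau(x,\cdot)$ be the transition law of (8). It is the law of the singular values of $\operatorname{diag}(x)+n^{-1/2}B_\tau$.

*Step 1: removing the coupling error.* Comparing two Gaussian matrices with different means gives
$$
d_{\rm TV}\{P_\tau(x,\cdot),P_\tau(x',\cdot)\}\le(n/\tau)^{1/2}|x-x'|.
$$
By Lemma C1, $\mathcal L(\tilde s(T))$ is therefore within
$$
O(n\delta\eta^{1/4}/\tau_0)+\mathbb P(\mathcal R^c)=O(n^{a-1/60})+o(1)=o(1)
$$
of $\mathbb EP_\tau(x+h,\cdot)$, where $x=s(t)+G(s(t))$.

*Step 2: shifting the outliers.* On $\mathcal R$, the first $K$ coordinates of $x$ are at distance at least $c$ from each other and from the rest. By Weyl's inequality, a solution started at $x$ keeps these distances above $c/2$ for time $\tau$, with probability $1-o(1)$.

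While it does so, translating the solution by $h$ changes the drift in (8) by $O(|h|)$ in each outlier coordinate and by $O(|h|/n)$ in every other coordinate. Apply Girsanov's theorem to this stopped change of drift, followed by Pinsker's inequality. The distance between $P_\tau(x+h,\cdot)$ and the translate of $P_\tau(x,\cdot)$ by $h$ is then
$$
O(\sqrt{n\tau}\,|h|)+o(1)=O(n^{a-1/60})+o(1).
$$

*Step 3: applying $G$ at time $T$ instead of time $t$.* For a rectangular matrix $Z$, let $G(Z)$ be obtained by applying $G$ to its singular values. The singular values of $Z_T+G(Z_t)$ have law $\mathbb EP_\tau(x,\cdot)$. Those of $Z_T+G(Z_T)$ are $s(T)+G(s(T))$. So it remains to compare these two matrices.

Since $G$ is odd, $G(Z)$ is the off-diagonal block of $\int\hat G(\xi)e^{i\xi\mathcal H}d\xi$, where $\mathcal H$ is the symmetrization of $Z$ used in Lemma B2. By Duhamel's formula, the derivative $DG(Z)$ is an integral of maps that multiply on the left and right by unitary functions of $\mathcal H$. As an operator on $\mathbb R^{np}$, it therefore satisfies
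$$
\|DG(Z)\|_{\rm op}\lesssim\delta,\qquad|DG(Z)-DG(Z')|\lesssim\delta\sqrt n\,|Z-Z'|. \tag{26}
$$
The factor $\sqrt n$ is the order of the Frobenius norm of a unitary factor.

Write $Z_t=J(Z_T)$, where $J(Z)=Z-(\tau/T)(Z-Z_0)+\Xi$ and the Brownian bridge term $\Xi$ is independent of $Z_T$. Condition on $\Xi$. Both ${\rm id}+G$ and ${\rm id}+G\circ J$ are diffeomorphisms, so we can define $v$ by
$$
{\rm id}+v=({\rm id}+G)^{-1}\circ({\rm id}+G\circ J).
$$
Then $|v(Z)|\lesssim\delta|J(Z)-Z|$, and
$$
Dv=\{I+DG(Z+v)\}^{-1}\{(1-\tau/T)DG(J(Z))-DG(Z+v)\}.
$$
By (26), $\|Dv\|_{\rm op}\lesssim\delta$ and $|Dv|\lesssim\delta\sqrt n|J(Z)-Z|+n\delta\tau$.

The matrix $Z_T$ is Gaussian, with covariance $(T/n)I$. By a change of variables and Gaussian integration by parts, the Kullback–Leibler divergence of $Z_T+v(Z_T)$ from $Z_T$ equals
$$
\mathbb E\Big\{\frac n{2T}|v|^2+\operatorname{tr}Dv-\log\det(I+Dv)\Big\}\lesssim\mathbb E(n|v|^2+|Dv|^2).
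$$
Since $\mathbb E|Z_t-Z_T|^2=p\tau$, its average over $\Xi$ is $O(n^2\delta^2\tau)=O(n^{2a-1/30})=o(1)$. Pinsker's inequality, followed by an application of ${\rm id}+G$, completes the proof. ∎

### C.3 From a smooth map to a deterministic shift

Write $s=s(T)$, and let
$$
\mathcal B=\{s\in(0,\infty)^N:|s_j^2-\gamma_j|\le n^a\Delta_j\text{ for all }j\}.
$$
This is a product of intervals, and $\mathbb P(s\in\mathcal B)\to1$. The Jacobian of the singular value decomposition shows that, on $s_1>\dots>s_N>0$, the density of $s$ given $Z_0$ is
$$
\mathsf p(s)\propto\varpi(s)\,e^{-n|s|^2/(2T)}I(s),\qquad I(s)=\iint\exp\Big\{\frac nT\sum_js_j(O_1Z_0O_2)_{jj}\Big\}dO_1\,dO_2 .
$$
Here $O_1,O_2$ are Haar orthogonal matrices. We set $\mathsf p=0$ elsewhere. We need only two facts about $I$: the function $\log I$ is convex, and $|\partial_j\log I|\le n\|Z_0\|_{\rm op}/T\lesssim n$.

**Lemma C3.** *With probability tending to one,*
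$$
\sum_{i,j>K,\ i\ne j}\frac{\Delta_i^2}{(s_i-s_j)^2}\le n^{1+17a}.
$$

*Proof.* Let $k=\lceil n^{2a}\rceil$. If $i,j>K$ and $|i-j|\ge k$, then the square-root behavior of the density gives
$$
|\gamma_i-\gamma_j|\gtrsim|i-j|/n+k^{2/3}(\Delta_i+\Delta_j).
$$
Since $k^{2/3}\gg n^a$, it follows that $|s_i-s_j|\gtrsim|i-j|/n$ on $\mathcal B$ for such pairs.

Fix $K<i<N$. On $\mathcal B$, there is an index $l\in(i-k,i]$ with $l>K$ such that either $l=K+1$ or $s_{l-1}-s_l\ge c/n$. Let $A_l$ be the subset of $\mathcal B$ on which $l$ has this property and $0<s_i-s_{i+1}\le x$.

On $A_l$, increase $s_l,\dots,s_i$ by $u\le u_0:=1/(nk^3)$. This affects $\mathsf p$ as follows.

- The factor $s_i-s_{i+1}$ is multiplied by at least $u/x$.
- The only factors of $\varpi$ that decrease are $s_j-s_{j'}$ with $j<l\le j'\le i$. The sum of their reciprocals is $O\{k(kn+n\log n)\}$, so their product is multiplied by $1-O(1/k)$.
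- The remaining part of $\mathsf p$ is multiplied by at least $e^{-Cnku}=1-o(1)$.

Thus the density is multiplied by at least $u/(2x)$. The translates of $A_l$ for $u=2x,4x,\dots\le u_0$ are disjoint, and their probabilities sum to at most one. Hence $\mathbb P(A_l)\lesssim(x/u_0)^2$. Summing over $l$,
$$
\mathbb P(s\in\mathcal B,\ s_i-s_{i+1}\le x)\lesssim k^7n^2x^2 .
$$

So with probability $1-o(1)$, $s\in\mathcal B$ and all gaps exceed $n^{-2}$. On this event, each inverse squared gap has expectation $O(k^7n^2\log n)$. Therefore $\sum_{j\ne i}(s_i-s_j)^{-2}$ has expectation $O(k^8n^2\log n)$ there. The result follows from $\sum_i\Delta_i^2\lesssim1/n$ and Markov's inequality. ∎

**Lemma C4.** *Let $v(s)=(v_j(s_j))_{j\le N}$ be smooth on $\mathcal B$, with $\max_j|v_j'|<1$. Suppose that*
$$
\Upsilon:=n|v|^2+\sum_j(v_j')^2+\sum_{i<j}\frac{(v_i-v_j)^2}{(s_i-s_j)^2}\xrightarrow{\ \mathbb P\ }0 .
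$$
*Then $d_{\rm TV}\{\mathcal L(s+v(s)),\mathcal L(s)\}\to0$, for any definition of $v$ outside $\mathcal B$.*

*Proof.* Define
$$
\rho_\pm=1_{\mathcal B}(s)\,\frac{\mathsf p(s\pm v)}{\mathsf p(s)}\prod_j(1\pm v_j').
$$
The maps ${\rm id}\pm v$ are injective on $\mathcal B$, so $\mathbb E\rho_\pm\le1$.

Each linear factor $l$ of $\varpi$ contributes $1-l(v)^2/l(s)^2$ to $\rho_+\rho_-$. The Gaussian factor contributes $e^{-n|v|^2/T}$, and $I$ contributes at least one, by log-convexity. The coordinates of $s$ are bounded below on $\mathcal B$. Hence $\rho_+\rho_-\ge e^{-C\Upsilon}$ whenever $s\in\mathcal B$ and $\Upsilon$ is small.

The average $(\rho_++\rho_-)/2$ is thus at least $1-o_{\mathbb P}(1)$ and has mean at most one. So it tends to one in probability. Since $(\rho_+-\rho_-)^2=(\rho_++\rho_-)^2-4\rho_+\rho_-$, it follows that $\rho_+\to1$ in probability. For every Borel set $A$,
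$$
\mathbb P(s\in A)\ge\mathbb E\{\rho_+1_A(s+v)\}\ge\mathbb P(s+v\in A)-\mathbb E(1-\rho_+)_+ .
$$
The last expectation tends to zero and does not depend on $A$. ∎

*Proof of Theorem 2.* On $\mathcal B$, define
$$
v_j(s_j)=\big[\{s_j+G(s_j)+h_j\}^2-\tilde\gamma_j+\gamma_j\big]^{1/2}-s_j .
$$
By Lemma C2, the law of $\tilde\lambda-\tilde\gamma$ is within $o(1)$ of that of $((s_j+v_j)^2-\gamma_j)_{j\le N}$. It therefore suffices to check the hypotheses of Lemma C4.

For $j\le K$, the formula for $h_j$ gives $v_j=o(n^{-1/2})$ and $v_j'=o(1)$. For $j>K$, Lemma A2(b) gives
$$
(s_j+v_j)^2=\lambda_j+(g_t-g)(\lambda_j)+\{g(\lambda_j)-g(\gamma_j)\}+O(\delta^2),
$$
where the last term does not depend on $s$. By (20), $v_j'=O(\delta)$ and
$$
v_j=v^\circ(s_j)+O(\delta n^a\Delta_j),\qquad v^\circ(x):=\{x^2+(g_t-g)(x^2)\}^{1/2}-x .
$$
Near $\sqrt S$, both the size and the Lipschitz constant of $v^\circ$ are $o(1/n)$.

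It follows that $n|v|^2+\sum_j(v_j')^2=o(1)$. In the last sum defining $\Upsilon$, the pairs involving an outlier contribute $o(1)$, and so do the differences of $v^\circ$. By Lemma C3, the remaining contribution is
$$
O_{\mathbb P}(\delta^2n^{2a}n^{1+17a})=O_{\mathbb P}(n^{-1+21a})=o_{\mathbb P}(1).
$$
So Lemma C4 applies. Every subsequence therefore has a further subsequence along which the distance in Theorem 2 tends to zero, which proves the theorem. ∎

## Appendix D. Proofs of the remaining results in Section 4

*Proof of Proposition 1.* We may assume that $a\le1/100$. Lemma B1, applied with the second model equal to the first, gives $|\lambda-\gamma|\prec n^{-1/2}$. By A3 and (4),
$$
|\hat\gamma-\gamma|\le2|\lambda-\gamma|+n^{-1/2}.
$$
So with probability tending to one, $(\hat K,\hat\sigma)$ lies in the non-random set
$$
\mathcal C_n=\{(k,\nu)\in\mathcal P_\varepsilon:|\gamma(k,\nu)-\gamma|\le n^{-1/2+a/2}\}.
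$$
Relation (6) and the results of Appendix A hold along every sequence chosen from $\mathcal C_n$, and hence uniformly over these sets. They give $\hat K=K$ and the bound on $\hat\gamma_j-\gamma_j$. The bound on the edge follows from Lemma A2(a), because the edge is the minimum of $\psi_T$ on a real neighborhood of the rightmost point of $\Gamma$.

By (6), $p^{-1}\sum_j(\hat\sigma_j^2-\sigma_j^2)\to0$ in probability. The i.i.d. variables $p^{-1/2}(|y_i|^2-\operatorname{tr}\Sigma)$ have bounded fourth moments, so $(\hat V-\operatorname{var}|y_1|^2)/p\to0$ in probability. Hence $\hat\kappa-\kappa\to0$ in probability. ∎

*Proof of Theorem 1.* Take $a=1/100$ in $\mathcal C_n$. Choose $\epsilon_n\to0$ such that $\mathbb P(|\hat\kappa-\kappa|\le\epsilon_n)\to1$. Since $\kappa-1=\operatorname{var}(x^2)\ge2\theta^2$, the numbers within $\epsilon_n$ of $\kappa$ lie in a compact subset of $(1,\infty)$. Over such a set, the entry laws of Section 3 satisfy A2 uniformly.

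Theorem 2 thus applies to every deterministic sequence of bootstrap models with parameter in $\mathcal C_n$ and fourth moment within $\epsilon_n$ of $\kappa$. Applying it to a sequence that nearly maximizes the distance shows that the supremum over these models tends to zero. The fitted model is one of them with probability tending to one. ∎

*Proof of Corollary 1.* By Theorem 1, there are numbers $\epsilon_n\to0$ such that, with probability tending to one, the true and bootstrap distribution functions of the statistic differ by at most $\epsilon_n$. On this event, $\hat q$ lies between the true quantiles of levels $1-\alpha-\epsilon_n$ and $1-\alpha+\epsilon_n$. This proves the first two claims. The weighted maximum has no atoms, because $\lambda$ has a density. ∎

*Proof of Corollary 2.* By Theorem 1, the conditional law of $(\lambda_j^\star)_{j\le d}$ is within $o_{\mathbb P}(1)$ in total variation of the law of $(\lambda_j)_{j\le d}$ translated by $(\hat\gamma_j-\gamma_j)_{j\le d}$. By Proposition 1, this translation is $o_{\mathbb P}(n^{-2/3})$. After multiplication by a factor of order one, $n^{2/3}(\lambda_j-E_+)_{j\le d}$ converges to the joint Tracy–Widom law (Knowles & Yin, 2017, Corollary 3.19). That law has continuous marginals, so the translation changes the distribution function by $o_{\mathbb P}(1)$ uniformly. ∎

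*Proof of Proposition 2.* The log-likelihood ratio between the two Gaussian models is an affine function of a $\chi^2_{np}$ variable. Under $\Sigma$, it converges to $\mathcal N(-y/4,y/2)$. The two models are therefore mutually contiguous.

In both, $\sum_j\lambda_j$ is asymptotically normal after centering, with variance $2y\int\sigma^2dH$. The difference of the two means tends to $y\int\sigma\,dH>0$. Hence the two laws of $\lambda$ remain a positive distance apart in total variation. An estimator that approaches the first law under $\Sigma$ also approaches it under $(1+1/n)\Sigma$, by contiguity. It cannot then approach the second. ∎
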